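\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newtheorem*{conjecture}{Conjecture}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\ccA}{\mathscr A}
\newcommand{\eps}{\varepsilon}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\phi}{\varphi}

\begin{document}

\title{Ionization Bounds for Atoms at All Large Times}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the time-dependent Hartree equation for an atom of nuclear charge $Z$, with arbitrary data of finite energy. We prove that the number of electrons in any fixed ball is asymptotically at most $\gamma_*Z$, for a universal constant $\gamma_*<2$, and at most $1.356\,Z$ for radial data. No average over time is taken. The previous bounds, due to Lenzmann and Lewin, were $4Z$ and $2Z$, and they held in time average only. We also find the optimal bound on the time-averaged local kinetic energy. Finally, we show that the many-body atomic Hamiltonian has no eigenvalue when $N\geq 2Z+2\sqrt Z+1$.
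\end{abstract}

\maketitle

\section{Introduction and Main Result}

A nucleus surrounded by too many electrons is expected to expel the surplus. The stationary form of this statement, that very negative ions have no ground state, has a long history; see the review \cite{Nam-22}. Much less is known about the dynamical form, which asks how much charge can be found near the nucleus at a late time.

We study this question for the Hartree equation
\begin{equation}\label{eq:H}
i\partial_tu=\Big(-\Delta-\frac Z{|x|}+|u|^2*\frac1{|x|}\Big)u,\qquad u(0)=u_0\in H^1(\R^3),
\end{equation}
with $Z>0$. It has a unique global solution, which is bounded in $H^1$, depends continuously on $u_0$, and stays in $H^2$ if $u_0\in H^2$ (see \cite{CG}). The flow conserves the number of electrons, or mass, $N=\int|u|^2$ and the energy
$$\cE_Z(u)=\int|\nabla u|^2-Z\int\frac{|u|^2}{|x|}+\frac12\iint\frac{|u(x)|^2|u(y)|^2}{|x-y|}\,dx\,dy.$$

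Let $\ccA_Z$ be the set of stationary states, that is, of all $u\in H^1(\R^3)$ for which $e^{-i\lambda t}u$ solves \eqref{eq:H} for some real $\lambda$. By scaling, the supremum of their masses has the form $\gamma_cZ$. The energy $\cE_Z$ has a minimizer over all of $H^1(\R^3)$, which is unique up to a phase and radial \cite{BBL,Lieb-81}. We write $t_cZ$ for its mass and $-e_cZ^3$ for its energy. Numerically $t_c\simeq1.21$ \cite{Baum}, and it is conjectured that $\gamma_c=t_c$ \cite{Nam-22}. The argument of Benguria and Lieb \cite{Lieb-84} gives the upper bound $2$, and Benguria and Tubino \cite{BT} proved that $t_c<1.5211$.

Lenzmann and Lewin proposed that stationary states also govern the dynamics.

\begin{conjecture}[{\cite[Conjecture 2]{LL}}]
Every solution of \eqref{eq:H} satisfies, for all $r>0$,
$$\limsup_{t\to\infty}\int_{|x|\leq r}|u(t)|^2\leq\gamma_cZ,\qquad
\limsup_{t\to\infty}\int_{|x|\leq r}|\nabla u(t)|^2\leq\sup_{v\in\ccA_Z}\int|\nabla v|^2.$$
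\end{conjecture}

Their main theorem bounds the \emph{time averages} of these two quantities by $4Z$ and $Z^3$ in general, and by $2Z$ and $Z^3/2$ for radial data. The method was carried over to the Vlasov and Thomas--Fermi dynamics in \cite{CS}, but to our knowledge the bounds for \eqref{eq:H} have not been improved. The recent large-data scattering theory of \cite{Xie} concerns a repulsive nucleus. We prove the following.

\begin{theorem}[Long-time behavior in Hartree theory]\label{thm:main}
There is a universal constant $\gamma_*<2$ such that, for all $Z>0$, $u_0\in H^1(\R^3)$ and $r>0$, the solution of \eqref{eq:H} satisfies
\begin{equation}\label{eq:mass}
\limsup_{t\to\infty}\int_{|x|\leq r}|u(t,x)|^2\,dx\leq\gamma_*Z.
\end{equation}
If $u_0$ is radial, then
\begin{equation}\label{eq:mass-rad}
\limsup_{t\to\infty}\int_{|x|\leq r}|u(t,x)|^2\,dx\leq\frac{28-\sqrt5}{19}\,Z<1.356\,Z.
\end{equation}
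Moreover, for every $u_0\in H^1(\R^3)$,
\begin{equation}\label{eq:kin}
\limsup_{T\to\infty}\frac1T\int_0^Tdt\int_{|x|\leq r}|\nabla u(t,x)|^2\,dx\leq e_cZ^3=\max_{v\in\ccA_Z}\int|\nabla v|^2,
\end{equation}
and $e_c<0.151$.
\end{theorem}

The bounds \eqref{eq:mass} and \eqref{eq:mass-rad} have the pointwise form of the conjecture, so they also exclude rare returns of a large charge to the nucleus. Applied to the minimizer, \eqref{eq:mass-rad} gives $t_c<1.356$, which improves on the stationary result of \cite{BT}. The bound \eqref{eq:kin} is the time-averaged version of the second half of the conjecture, and its constant is optimal.

The conjecture itself remains open. We do not reach the constant $\gamma_c$, and we do not remove the average in \eqref{eq:kin}. Our proof that $\gamma_*<2$ uses compactness and gives no numerical value below $2$.

\subsection*{Strategy of the Proof}
Our starting point is the virial identity of \cite{LL} with the weight $|x|^3$, whose vector field is $|x|x$. The kernel of the repulsive term has minimum $1/2$, which is the origin of the constant $4$. By writing this term with the Maxwell stress tensor, we show that it can only decrease under spherical averaging of the density. This gives the constant $2$ without symmetry.

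To remove the time average, we prove that any weak limit of $u(t)$ generates a solution which sends no mass to infinity at positive speed. We then bound the total mass of such \emph{non-radiative} solutions, by running the virial argument on the moving scale $|x|\sim|t|^{2/3}$. The scheme of combining almost monotone quantities with a rigidity statement for the limit is familiar from \cite{MM}. Convex weights on cones go back to $N$-body scattering theory \cite{Graf}, and exterior Morawetz estimates are used for related purposes in \cite{LS,SS}.

The value $2$ is a natural barrier, because a thin spherical shell of charge $2Z$ is a classical equilibrium. We pass it in two ways. For radial solutions we multiply the vector field by an increasing function of the enclosed charge, so that the outer layers count more. The current terms then cancel as in the bilinear virial identities of \cite{PV}. The remaining terms are written as a sum of squares, by integrations by parts in the spirit of \cite{JM}.

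For general solutions, we show that a non-radiative solution of mass close to $2Z$ is almost static and almost radial on its largest scale. The force just outside this scale is then repulsive. A Carleman estimate, related to those of \cite{FH,EKPV}, bounds the size of the solution by a universal constant. The kinetic term in the virial identity then provides a definite gain.

\subsection*{Extension: Many-Body Schr\"odinger Theory}
The positivity behind the constant $2$ survives for point charges, up to a self-energy. In Section~\ref{sec:many} we use this to improve the bound $4Z+1$ of \cite{LL} for the absence of all eigenvalues of the atomic Hamiltonian.

\section{Virial Estimates}\label{sec:virial}

If $u$ solves \eqref{eq:H} with charge $1$, then $Z^2u(Z^2t,Zx)$ solves it with charge $Z$. We therefore take $Z=1$ until Section~\ref{sec:many}.

We write $r=|x|$, $\omega=x/r$, and use $\perp$ for the component orthogonal to $\omega$. Let
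$$\rho=|u|^2,\qquad j=2\,\mathrm{Im}(\bar u\nabla u),\qquad E(x)=\int\frac{x-y}{|x-y|^3}\rho(y)\,dy,$$
and
$$n=r^2\!\int_{S^2}\rho\,d\omega,\qquad \iota=r^2\!\int_{S^2}\omega\cdot j\,d\omega,\qquad \tau=4\int_{S^2}|\partial_r(ru)|^2d\omega.$$
The charge inside the sphere of radius $r$ is $m(t,r)=\int_0^rn$, and the charge outside is $q=N-m$. For functions of $(t,r)$, a prime denotes $\partial_r$. A dot denotes a time derivative. The continuity equation and the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:cont}
\dot n=-\iota',\qquad \dot m=-\iota,\qquad n\tau\geq n'^2+\iota^2,
\end{equation}
with equality in the last relation for radial $u$. Quotients by $n$ or $\rho$ are set to zero where the denominator vanishes.

Let $g(t,r)$ be bounded, with bounded $\dot g,g',g''$ and with $g(t,0)=0$. The virial identity of \cite[Section 3, Step 1]{LL}, with $g$ the radial derivative of the weight, reads
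\begin{equation}\label{eq:vir}
\frac d{dt}\int g\iota\,dr=\int\Big(\dot g\iota+g'\tau+g''n'-\frac{2g}{r^2}n\Big)dr+4\int\frac gr|\nabla^\perp u|^2dx+I_g,
\end{equation}
where
$$I_g=2\int g\,\omega\cdot E\,\rho\,dx=\iint\frac{\big(g(|x|)\omega_x-g(|y|)\omega_y\big)\cdot(x-y)}{|x-y|^3}\rho(x)\rho(y)\,dx\,dy.$$
If $g$ is non-decreasing, then $g\omega$ is the gradient of a convex function, so the last kernel is non-negative. If $\rho$ is radial, Newton's theorem gives $I_g=2\int r^{-2}g\,m\,n\,dr$.

All computations are made for $H^2$ solutions. The resulting inequalities are understood after integration in time. In that form they contain only quantities which are continuous on $H^1$, and they extend to all solutions by approximation.

\begin{lemma}[The repulsion]\label{lem:rep}
If $0\leq rg'\leq2g$, then
$$I_g\geq2\int\frac g{r^2}\,m\,n\,dr+\frac1{4\pi}\int g'|E^\perp|^2dx.$$
\end{lemma}

\begin{proof}
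We have $E\in H^1(\R^3)$, $\operatorname{curl}E=0$ and $\operatorname{div}E=4\pi\rho$. Hence $4\pi\rho E=\operatorname{div}(E\otimes E-\frac12|E|^2\mathrm{Id})$. The Jacobian matrix of $g\omega$ has the eigenvalue $g'$ in the direction $\omega$, and $g/r$ in the orthogonal directions. An integration by parts gives
$$I_g=\frac1{4\pi}\int\Big(g'|E^\perp|^2+\Big(\frac{2g}r-g'\Big)(\omega\cdot E)^2\Big)dx.$$
By Gauss' law and the Cauchy--Schwarz inequality, $\int_{S^2}(\omega\cdot E)^2d\omega\geq4\pi m^2/r^4$. The second term therefore contributes at least $-\int(g/r^2)'m^2\,dr=2\int r^{-2}g\,m\,n\,dr$.
\end{proof}

\begin{remark}
With $h=(1+r^2/R^2)^{-1}$ and $g=r^2h$, the lemma gives $I_g\geq(\int h\rho)^2$. This is the only property of radial solutions used in \cite{LL}. Their explicit finite-time estimate for radial data therefore holds for all data.
\end{remark}

We call $b\in C^3([0,\infty))$ a \emph{profile} if $b(0)=b'(0)=0$, if $0\leq b'(s)\leq C(1+s)^{-3}$, and if $b''$ and $b'''$ are bounded. Then $b(s)\leq C\min(1,s^2)$, and $\beta(s):=\int_0^s\sigma b'(\sigma)\,d\sigma$ is bounded.

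Fix a smooth non-increasing function $\vartheta$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Our basic profile is
$$b_0(s)=\int_0^s2\sigma\vartheta(\sigma)\,d\sigma.$$
It equals $s^2$ on $[0,1]$, is constant on $[2,\infty)$, and satisfies $sb_0'\leq2b_0$. For this profile $\beta=\frac23s^3$ on $[0,1]$, and hence
\begin{equation}\label{eq:b0}
0\leq1-b_0(s)/s^2\leq\tfrac32\beta(s)\qquad\text{for all }s>0.
\end{equation}

The next lemma is the source of the radial constant. We set
$$\alpha=\frac{10+\sqrt5}{19},\qquad\text{so that}\qquad19\alpha^2-20\alpha+5=0.$$

\begin{lemma}[A weight depending on the enclosed charge]\label{lem:sos}
Let $u\in H^1$ be radial, let $B$ be a profile, and let $\chi(m)=(M-m)^{-\alpha}$ with $M>N$. Then $g=\chi(m)B$ satisfies
$$\int\Big(g'\frac{n'^2}n+g''n'\Big)dr\geq-\int B'''\chi(m)\,n\,dr.$$
\end{lemma}

\begin{proof}
Below, $\chi$ and its derivatives are evaluated at $m(r)$. Since $m'=n$, the integrand on the left is
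$$B''\chi n'+B'\Big(\chi\frac{n'^2}n+2\chi'nn'\Big)+B\big(2\chi'n'^2+\chi''n^2n'\big).$$
Let $c=4\chi'^2/\chi-\chi''$, viewed as a function of $m$. We add the derivative of $-B''\chi n+B'\chi'n^2+Bcn^3$, an expression which vanishes at $0$ and at infinity. The integrand becomes
$$-B'''\chi n+B'\frac\chi n\Big(n'+\frac{2\chi'}\chi n^2\Big)^2+B\big(2\chi'n'^2+(\chi''+3c)n^2n'+c'n^4\big).$$
With $Q=M-m$ we have $c=\alpha(3\alpha-1)Q^{-\alpha-2}$, and the last bracket equals
$$\alpha Q^{-\alpha-1}\Big(2n'^2+(10\alpha-2)\,n'\,\frac{n^2}Q+(3\alpha-1)(\alpha+2)\frac{n^4}{Q^2}\Big).$$
The discriminant of this quadratic form is $4(19\alpha^2-20\alpha+5)=0$, so the bracket is non-negative.
\end{proof}

We say that $\chi$ is \emph{admissible} if $\chi\equiv1$, or if $u$ is radial and $\chi$ is as in Lemma~\ref{lem:sos}. Given a profile $b$ and an admissible $\chi$, we define
$$P_R(t)=\int\chi(m)\,b(r/R)\,\iota\,dr,\qquad\mu_R(t)=\int\chi(m)\,\beta(r/R)\,n\,dr,$$
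and $\Theta=\int_0^N\chi(m)(m-1)\,dm$.

\begin{lemma}[The virial estimate on a moving scale]\label{lem:mov}
Let $a(t)\geq1$ be of class $C^2$ on an interval, and let $Y=P_a-\dot a\mu_a$. Then
\begin{equation}\label{eq:mov1}
\dot Y\geq-\ddot a\mu_a-Ca^{-2}.
\end{equation}
If $b=b_0$, then
\begin{equation}\label{eq:mov2}
\dot Y\geq\cD-\ddot a\mu_a+a^{-2}\big(2\Theta-3N\mu_a-C/a\big)
\end{equation}
with a function $\cD(t)\geq0$. The constants depend only on $b$, $\chi$ and an upper bound for $N$. For $\chi\equiv1$, the function $\cD$ satisfies
\begin{align}
a^2\cD&\geq\frac1{2\pi}\int_{|x|\leq a}|x|\Big(\frac{|j-(\dot a/a)x\rho|^2}\rho+|E^\perp|^2\Big)dx,\label{eq:D1}\\
a^2\cD&\geq8\int_0^ar\,\big|(\sqrt n)'\big|^2dr.\label{eq:D2}
\end{align}
\end{lemma}

\begin{proof}
Let $s=r/a$ and $g=\chi(m)b(s)$. By \eqref{eq:cont} we have $\partial_t(\chi n)=-(\chi\iota)'$. Therefore
$$-\frac d{dt}(\dot a\mu_a)=-\ddot a\mu_a+\frac1a\int\chi b'(s)\big(\dot a^2s^2n-\dot as\iota\big)dr,$$
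while $\dot g=-\chi'b(s)\iota-(\dot a/a)\chi sb'(s)$.

For $\chi\equiv1$, the identity \eqref{eq:vir} now gives
$$\dot Y=\mathcal K-\ddot a\mu_a-a^{-3}\int b'''(s)\,n\,dr-2\int\frac g{r^2}n\,dr+I_g,$$
where
$$\mathcal K=\int\Big(\frac{b'(s)}a\Big|2\partial_ru+\frac{2u}r-i\dot asu\Big|^2+\frac{4b(s)}r|\nabla^\perp u|^2\Big)dx.$$

For radial $u$, the term $-\chi'b\iota^2$ in $\dot g\iota$ cancels with the term $\chi'b\iota^2$ in $g'\tau$. We obtain
$$\dot Y=\frac1a\int\chi b'(s)\frac{(\iota-\dot asn)^2}n\,dr+\int\Big(g'\frac{n'^2}n+g''n'\Big)dr-\ddot a\mu_a+2\int\frac g{r^2}(m-1)n\,dr.$$
The second integral is at least $-Ca^{-3}$, by Lemma~\ref{lem:sos}.

In both cases \eqref{eq:mov1} follows from $g/r^2\leq Ca^{-2}$ and $I_g\geq0$. For $b=b_0$, the bound \eqref{eq:b0} yields
$$2\int\frac g{r^2}(m-1)n\,dr\geq a^{-2}(2\Theta-3N\mu_a).$$
This proves \eqref{eq:mov2} with $\cD=0$ when $\chi\not\equiv1$. When $\chi\equiv1$, we use Lemma~\ref{lem:rep} and take $\cD=\mathcal K+(4\pi)^{-1}\int g'|E^\perp|^2$. For $r\leq a$ we have $g=r^2/a^2$. The bound \eqref{eq:D1} follows by multiplying the expressions inside the squares by $\bar u/|u|$ and keeping imaginary parts. The bound \eqref{eq:D2} follows from $\tau-2w\iota+w^2n\geq n'^2/n$, with $w=\dot as$.
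\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

We call a solution $u\in C(\R;H^1)$ \emph{non-radiative} if
$$\lim_{|t|\to\infty}q(t,\eta|t|)=0\qquad\text{for every }\eta>0.$$
This property is invariant under time translations. Step 1 reduces the mass bounds to the case of such solutions. Steps 2 to 5 bound their total mass, and Step 6 treats the kinetic energy.

\subsection*{Step 1. Weak Limits Do Not Radiate}

Let $R\geq1$. Suppose that $a\geq R$ is affine on $[t_1,t_2]$, with $R^{-1/2}\leq|\dot a|\leq2R^{-1/2}$. Then $\int_{t_1}^{t_2}a^{-2}dt\leq R^{-1/2}$. Since $\mu_a$ is bounded, \eqref{eq:mov1} gives
\begin{equation}\label{eq:mono}
P_{a(t_2)}(t_2)\geq P_{a(t_1)}(t_1)-CR^{-1/2}.
\end{equation}

\begin{lemma}[Weak limits]\label{lem:limit}
Let $u$ be any solution. If $t_k\to\infty$ and $u(t_k)$ converges weakly in $H^1$, then the solution $u_*$ which has this limit as initial datum is non-radiative.
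\end{lemma}

\begin{proof}
Take $b=b_0$ and $\chi\equiv1$. Fix $R\geq1$ and let $\eta=R^{-1/2}$. For $a(t)=\eta t$, the function $Y$ of Lemma~\ref{lem:mov} is bounded and satisfies $\dot Y\geq-C(\eta t)^{-2}$. It thus has a limit $\ell$ as $t\to\infty$, and
$$\limsup_{t\to\infty}|P_{\eta t}(t)-\ell|\leq C\eta.$$

Let $R'\geq R$ and $t_0>R'/\eta$. The graph of $t\mapsto R'+2\eta|t-t_0|$ meets that of $t\mapsto\eta t$ at the times $t_-=(2t_0+R'/\eta)/3$ and $t_+=2t_0-R'/\eta$. Applying \eqref{eq:mono} on $[t_-,t_0]$ and on $[t_0,t_+]$, we find
$$P_{\eta t_-}(t_-)-C\eta\leq P_{R'}(t_0)\leq P_{\eta t_+}(t_+)+C\eta.$$
Both $t_\pm$ tend to infinity with $t_0$. We deduce that
\begin{equation}\label{eq:diff}
\limsup_{t\to\infty}|P_R(t)-P_{R'}(t)|\leq CR^{-1/2}\qquad\text{for all }R'\geq R\geq1.
\end{equation}

The functions $u(t_k+\cdot)$ are bounded in $H^1$, with time derivatives bounded in $H^{-1}$. A subsequence converges in $L^2_{\rm loc}$, locally uniformly in time, and weakly in $H^1$ at each time. The Hartree potentials are uniformly bounded, and they converge pointwise because charge at distance $D$ contributes at most $N/D$. The limit therefore solves \eqref{eq:H} and lies in $L^\infty(\R;H^1)$. By Hardy's inequality, the nonlinearity is Lipschitz in $L^2$ on bounded subsets of $H^1$. Such solutions are thus unique, and the limit is $u_*$.

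The weight in $P_R-P_{R'}$ has compact support, so \eqref{eq:diff} passes to the limit. For the solution $u_*$, to which all quantities refer from now on, we obtain $|P_R(t)-P_{R'}(t)|\leq CR^{-1/2}$ for all $t\in\R$.

For $R'\geq3R$, let $\phi(r)=\int_0^r\big(b_0(\sigma/R)-b_0(\sigma/R')\big)d\sigma$. This function is non-decreasing, it satisfies $0\leq\phi\leq C\min(r,R')$, and $\phi(R')\geq R'-R-R'/3\geq R'/3$. Since $\frac d{dt}\int\phi n\,dr=P_R-P_{R'}$, we get
$$\frac{R'}3\,q(t,R')\leq C\int\min(r,R')\,n(0,r)\,dr+C|t|R^{-1/2}.$$
Now take $R'=\eta|t|$ with an arbitrary $\eta>0$. The integral is $o(|t|)$ by dominated convergence. Hence $\limsup_{|t|\to\infty}q(t,\eta|t|)\leq C\eta^{-1}R^{-1/2}$, and $R$ is arbitrary.
\end{proof}

Choose times $t_k$ which realize the $\limsup$ in \eqref{eq:mass} and along which $u(t_k)$ converges weakly. By Rellich's theorem, the $\limsup$ is at most the mass of $u_*$. If $u$ is radial, then so is $u_*$. It is therefore enough to bound the mass $N>0$ of a non-radiative solution.

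For such a solution, and for any profile and any admissible $\chi$, we have
\begin{equation}\label{eq:NR}
\sup_{t\in\R}|P_R(t)|\leq CR^{-1/2}\qquad\text{for all }R\geq1.
\end{equation}
Indeed, let $a(t)=R+R^{-1/2}|t-t_0|$. Then
$$|P_{a(t)}(t)|\leq C\|\nabla u(t)\|_{L^2}\Big(\int\min(1,r/a)^4\,n\,dr\Big)^{1/2},$$
which tends to $0$ as $|t|\to\infty$ because $u$ is non-radiative. Using \eqref{eq:mono} on each side of $t_0$ gives \eqref{eq:NR}.

\subsection*{Step 2. The Bounds $2$ and $2-\alpha$}

Let $u$ be non-radiative. We take $b=b_0$ and
\begin{equation}\label{eq:a}
a(t)=\big(R^{3/2}+\sigma|t|\big)^{2/3},\qquad\sigma=\sqrt{27N/2},\qquad R\geq1.
\end{equation}
For $t\neq0$ we have $-\ddot a=3Na^{-2}$. The terms containing $\mu_a$ in \eqref{eq:mov2} cancel, and
$$\dot Y\geq\cD+a^{-2}(2\Theta-C/R).$$
By \eqref{eq:NR}, $Y$ tends to $0$ as $|t|\to\infty$. Its jump at the origin is $Y(0-)-Y(0+)=\frac43\sigma R^{-1/2}\mu_R(0)$, and $\int_\R a^{-2}dt=6/(\sigma\sqrt R)$. Integrating over both half-lines, we arrive at
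\begin{equation}\label{eq:master}
\frac{\sigma\sqrt R}6\int_\R\cD\,dt+2\Theta\leq\frac CR+3N\mu_R(0).
\end{equation}
The right side tends to $0$ as $R\to\infty$, by dominated convergence. Hence $\Theta\leq0$.

For $\chi\equiv1$ we have $2\Theta=N(N-2)$, and so $N\leq2$. For radial $u$ we may take $\chi=(M-m)^{-\alpha}$ and let $M\downarrow N$. This gives
$$0\geq\int_0^N(N-m)^{-\alpha}(m-1)\,dm=\frac{N^{1-\alpha}\,(N-2+\alpha)}{(1-\alpha)(2-\alpha)}.$$
Thus $N\leq2-\alpha=(28-\sqrt5)/19$. We have proved \eqref{eq:mass-rad}, as well as \eqref{eq:mass} with the constant $2$.

\subsection*{Step 3. Solutions of Mass Close to $2$}

From now on $\chi\equiv1$. We call $(u_k,R_k)$ a \emph{critical sequence} if the $u_k$ are non-radiative solutions and
$$N_k\to2,\qquad R_k\to\infty,\qquad q_k(0,R_k)\to0.$$
The sequence remains critical if the $R_k$ are replaced by larger numbers.

\begin{lemma}[Static and radial limit]\label{lem:static}
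Let $(u_k,R_k)$ be critical, and let $T>0$. Then
\begin{equation}\label{eq:slow}
R_k^{-3/2}\int_{|t|\leq TR_k^{3/2}}\int_{|x|\leq3R_k}|x|\Big(\frac{|j_k|^2}{\rho_k}+|E_k^\perp|^2\Big)dx\,dt\longrightarrow0.
\end{equation}
If $|t_k|\leq TR_k^{3/2}$, then a subsequence of $R_k^3\rho_k(t_k,R_k\,\cdot)$ converges narrowly to a radial measure of mass $2$, supported in the closed unit ball.
\end{lemma}

\begin{proof}
We use \eqref{eq:master} with $R=AR_k$, where $A\geq\max(3,T^{2/3})$ is fixed. Since $\mu_R(0)\leq CA^{-3}+Cq_k(0,R_k)$, we obtain
$$\int_\R\cD\,dt\leq CR^{-1/2}\big(A^{-3}+o(1)\big).$$
For $|t|\leq TR_k^{3/2}$ we have $R\leq a\leq CR$ and $|\dot a|/a\leq CR^{-3/2}$. By \eqref{eq:D1}, the $\limsup$ of the quantity in \eqref{eq:slow} is at most $C(A^{-3/2}+TA^{-3})$, where the second term accounts for the drift $(\dot a/a)x\rho$. Letting $A\to\infty$ proves \eqref{eq:slow}.

Let $\nu_k(\theta)=R_k^3\rho_k(R_k^{3/2}\theta,R_k\,\cdot)$. Along a subsequence, $\nu_k(0)$ converges narrowly to a measure $\nu$ of mass $2$ on the closed unit ball. Let $\phi\in C_c^\infty(\{|y|<3\})$ be constant near the origin. The continuity equation gives
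$$\Big|\frac d{dt}\int\phi(x/R_k)\rho_k\,dx\Big|\leq C_\phi R_k^{-3/2}\Big(\int_{|x|\leq3R_k}|x|\frac{|j_k|^2}{\rho_k}\,dx\Big)^{1/2}.$$
By \eqref{eq:slow}, $\int\phi\,d\nu_k(\theta_k)\to\int\phi\,d\nu$ for every sequence $|\theta_k|\leq T$. These test functions are uniformly dense in $C_c(\{|y|<3\})$, and the total masses tend to $2$. Hence $\nu_k(\theta_k)\to\nu$ narrowly.

By \eqref{eq:slow} again, we can choose $\theta_k$ such that the field $\widetilde E_k$ of $\nu_k(\theta_k)$ satisfies $\int_{|y|<3}|y||\widetilde E_k^\perp|^2dy\to0$. The Coulomb potentials converge in the sense of distributions. It follows that $y\times\nabla(\nu*|y|^{-1})=0$ for $|y|<3$. The potential of $\nu$ is thus radial in this ball, and so is $\nu$.
\end{proof}

\subsection*{Step 4. A Carleman Estimate}

We fix $\delta\in(0,1/10]$ and a function $0\leq\psi\in C_c^\infty((1/2,3))$ such that
\begin{equation}\label{eq:psi}
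\psi\psi'\geq8\ \text{ on }[1-\delta,1+\delta],\qquad s^2\psi\psi'\geq-\tfrac14\ \text{ everywhere}.
\end{equation}
To construct it, take $\psi=4\sqrt{s-1+2\delta}$ on $[1-\delta,1+\delta]$. Extend this to a smooth non-decreasing function on $[0,3/2]$ which vanishes near $[0,1/2]$ and equals $8\sqrt\delta$ near $3/2$. For $s\geq3/2$, set $\psi=8\sqrt\delta\,\vartheta(s-1/2)$. Then \eqref{eq:psi} holds if $\delta$ is small. Like any non-negative function in $C_c^2$, it satisfies $\psi'^2\leq C\psi$.

\begin{lemma}[The outermost layer]\label{lem:carl}
If $(u_k,R_k)$ is critical, then for all large $k$
$$q_k\big(0,(1-\delta/4)R_k\big)\leq q_k(0,R_k)+1/R_k.$$
\end{lemma}

\begin{proof}
We drop the index $k$. The constants $c,C>0$ below do not depend on it. Define
$$G(s)=\frac{s^3}{1+s^3}\exp\Big(\sqrt R\int_0^s\psi\Big),\qquad p=\frac{G'}G=\sqrt R\,\psi+\frac3{s(1+s^3)}.$$
Let $W$ be a fixed smooth function with $W(s)=s$ on $[0,3]$ and $W=0$ on $[4,\infty)$. For a small universal $\kappa\in(0,1)$, to be chosen below, we now set
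$$a(t)=(R^3+\kappa t^2)^{1/3},\qquad s=r/a,\qquad g=G(s),\qquad w=\dot a\,W(s),$$
and we consider
$$X(t)=\int g\,(\iota-wn)\,dr.$$
For each $k$ the function $G$ is a profile. By \eqref{eq:NR}, $X(t)\to0$ as $|t|\to\infty$.

In \eqref{eq:vir} we drop the tangential term and use $\tau\geq(n'^2+\iota^2)/n$. With $\tilde\iota=\iota-wn$, the terms containing the current, together with those coming from $-\int gwn$, add up to
$$g'\frac{\iota^2}n+\big(\dot g-(gw)'\big)\iota-\partial_t(gw)\,n=g'\frac{\tilde\iota^2}n+(\dot g+wg'-gw')\tilde\iota-g(\dot w+ww')n.$$
We minimize this over $\tilde\iota$. For the other terms, the inequality $g'(n'+ng''/g')^2/n\geq0$ and an integration by parts give
$$\int\Big(g'\frac{n'^2}n+g''n'\Big)dr\geq\int\Big(g'''-\frac{g''^2}{g'}\Big)n\,dr.$$
Altogether,
\begin{equation}\label{eq:carl1}
\dot X\geq\int\Big(U_1-U_2-\frac{2g}{r^2}\Big)n\,dr+I_g,
\end{equation}
where
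\begin{align*}
U_1&=g'''-\frac{g''^2}{g'}=\frac G{a^3}\Big(pp'+p''-\frac{p'^2}p\Big),\\
U_2&=\frac{(\dot g+wg'-gw')^2}{4g'}+g(\dot w+ww')\\
&=G\Big(\frac{\dot a^2}{4a}\,\frac{(p(W-s)-W')^2}p+\ddot aW+\frac{\dot a^2}aW'(W-s)\Big).
\end{align*}
We estimate $U_1$, $U_2$ and $I_g$ in turn.

\smallskip
\emph{The term $U_1$.} For $s\leq1/2$ we have $G=s^3/(1+s^3)$, and $|U_1|\leq Ca^{-3}$. For $s\geq1/2$, the bound $\psi'^2\leq C\psi$ gives $pp'+p''-p'^2/p\geq R\psi\psi'-C\sqrt R\,s^{-2}$. Since $a\geq R$, we obtain
\begin{equation}\label{eq:U1}
U_1\geq\Big(\frac Ra\,s^2\psi\psi'-CR^{-1/2}\Big)\frac g{r^2}\qquad\text{for }s\geq\tfrac12.
\end{equation}

\emph{The term $U_2$.} We have $a\dot a^2\leq\kappa$ and $a^2|\ddot a|\leq\kappa$. For $s\leq4$, the function $1/p$ is bounded independently of $R$. The difference $W-s$ vanishes on the support of $\psi$. For $s\geq4$ we have $ps^2\leq3s^{-2}$. Hence $|U_2|\leq C\kappa\,g/r^2$, and we fix $\kappa$ so that
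\begin{equation}\label{eq:U2}
|U_2|\leq\frac g{4r^2}.
\end{equation}

\emph{The term $I_g$.} Let $L(t)=\max(R,a(t)/2)$. We claim that, for $k$ large,
\begin{equation}\label{eq:force}
\int_{|y|\leq(1+\delta/2)L(t)}\omega_x\cdot\frac{x-y}{|x-y|^3}\,\rho(t,y)\,dy\geq\frac3{2|x|^2}
\end{equation}
for all $t\in\R$ and all $|x|\geq(1+\delta)L(t)$. Suppose that this fails at times $t_k$, along a subsequence. The sequence $(u_k,L(t_k))$ is critical, and $|t_k|\leq(8/\kappa)^{1/2}L(t_k)^{3/2}$. By Lemma~\ref{lem:static}, a subsequence of the rescaled densities converges to a radial measure $\nu$ of mass $2$ in the closed unit ball. The functions $y\mapsto|x|\,x\cdot(x-y)/|x-y|^3$, with $|x|\geq1+\delta$, are uniformly bounded and equicontinuous on $\{|y|\leq1+\delta/2\}$. By Newton's theorem, each has integral $2$ against $\nu$. This contradiction proves \eqref{eq:force}.

Let $\Omega(t)=\{s\geq1+\delta\}$ if $a(t)\leq2R$, and $\Omega(t)=\{s\geq1-\delta\}$ otherwise. Take $x\in\Omega(t)$ and $|y|\leq(1+\delta/2)L(t)$. Then $|x|\geq(1+\delta)L(t)$ and $|x-y|\geq\delta|x|/3$. Moreover
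$$g(|y|)\leq e^{-c\sqrt R}\,g(|x|),$$
because $\psi$ has a positive integral over $[1+\delta/2,1+\delta]$ and over $[1-2\delta,1-\delta]$. The kernel of $I_g$ is non-negative, so we may keep only these pairs $(x,y)$ and the symmetric ones. By \eqref{eq:force},
\begin{equation}\label{eq:Ig}
I_g\geq\big(3-Ce^{-c\sqrt R}\big)\int_{\Omega(t)}\frac g{r^2}\,n\,dr.
\end{equation}

\emph{Conclusion.} We insert \eqref{eq:U1}, \eqref{eq:U2} and \eqref{eq:Ig} in \eqref{eq:carl1}, and use \eqref{eq:psi}. On $\Omega(t)$, the coefficient of $gn/r^2$ is at least $-\frac14-\frac14-2+3-o(1)$. On the rest of $\{s\geq1-\delta\}$ we have $R/a\geq1/2$ and $s\leq1+\delta$, so the coefficient is at least $4(0.9)^2-\frac14-2-o(1)$. The region $s\leq1-\delta$ contributes at least $-CG(1-\delta)a^{-2}$. For large $k$ we thus have
$$\dot X\geq\frac14\int_{s\geq1-\delta}\frac g{r^2}\,n\,dr-\frac{C\,G(1-\delta)}{a^2}.$$
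Integrating over $\R$ gives
\begin{equation}\label{eq:carl2}
\int_\R dt\int_{s\geq1-\delta}\frac{G(s)}{G(1-\delta)}\,\frac n{r^2}\,dr\leq CR^{-1/2}.
\end{equation}

It remains to pass to the time $t=0$. Let $0\leq\phi\leq1$ be smooth, equal to $1$ on $[1-\delta/4,1]$ and supported in $[1-\delta/2,2]$. Set $f(t)=\int\phi(r/R)^2n\,dr$. If $|t|\leq\sqrt R/4$ and $k$ is large, then $s\geq1-3\delta/4$ on the support of $\phi(r/R)$. There $G(s)\geq e^{c\sqrt R}G(1-\delta)$, and \eqref{eq:carl2} implies
\begin{equation}\label{eq:carl3}
\int_{|t|\leq\sqrt R/4}f(t)\,dt\leq CR^{3/2}e^{-c\sqrt R}.
\end{equation}
On the other hand, the continuity equation gives
$$\Big|\frac d{dt}\sqrt f\Big|\leq CR^{-3/2}\Big(\int_{|x|\leq3R}|x|\frac{|j|^2}\rho\,dx\Big)^{1/2}.$$
By \eqref{eq:slow}, for $k$ large and $|t|\leq\sqrt R/4$,
$$\big|\sqrt{f(t)}-\sqrt{f(0)}\big|\leq|t|^{1/2}R^{-3/4}\leq\tfrac12R^{-1/2}.$$
If $f(0)>1/R$, then $f\geq1/(4R)$ on this whole interval, which contradicts \eqref{eq:carl3}. Hence $f(0)\leq1/R$, and the lemma follows.
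\end{proof}

\subsection*{Step 5. The Constant $\gamma_*$}

By Lemma~\ref{lem:carl}, there is a universal $\eps\in(0,1/64]$ with the following property. If $u$ is non-radiative, $N\geq2-\eps$, $R\geq1/\eps$ and $q(0,R)\leq\eps$, then
\begin{equation}\label{eq:iter}
q\big(0,(1-\delta/4)R\big)\leq q(0,R)+1/R.
\end{equation}
Otherwise, counterexamples for $\eps=1/k$ would form a critical sequence violating the lemma.

Let $u$ be non-radiative with $N\geq2-\eps$. Set $r_0=8/(\delta\eps)$ and $r_i=(1-\delta/4)^{-i}r_0$, so that $\sum_{i\geq1}1/r_i\leq\eps/2$. We start from an index $i$ with $q(0,r_i)\leq\eps/2$ and apply \eqref{eq:iter} repeatedly, down to $r_0$. This gives $q(0,r_0)\leq\eps$. By invariance under time translations,
$$q(t,r_0)\leq\eps\qquad\text{for all }t\in\R.$$

Let $\zeta$ be continuous, equal to $1$ on $[0,r_0]$, affine on $[r_0,2r_0]$, and zero afterwards. Hardy's inequality on the half-line gives, at every time,
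$$1\leq\int\zeta^2n\,dr\leq4\int r^2\big|(\zeta\sqrt n)'\big|^2dr\leq16r_0\int_0^{2r_0}r\big|(\sqrt n)'\big|^2dr+32\eps.$$
We return to the scale \eqref{eq:a}, with $R\geq2r_0$. By \eqref{eq:D2} and $32\eps\leq1/2$, we have $a^2\cD\geq1/(4r_0)$. Letting $R\to\infty$ in \eqref{eq:master}, we find $N(2-N)\geq1/(4r_0)$. Every non-radiative solution therefore satisfies
$$N\leq\gamma_*:=2-\min\Big(\eps,\frac1{8r_0}\Big).$$
Together with Step 1, this proves \eqref{eq:mass}.

\subsection*{Step 6. The Local Kinetic Energy}

Let $u$ be any solution. As in \cite{LL}, we use a localized quadratic weight, but we keep the repulsion in order to recover the full energy. Take $g(r)=\int_0^r\vartheta(\sigma/R)\,d\sigma$ with $R\geq1$. This function is bounded and concave, and it equals $r$ on $[0,R]$. Let $v=\vartheta(2r/R)u$, which is supported in $\{r\leq R\}$ and equals $u$ on $\{r\leq R/2\}$. Integrations by parts give
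\begin{gather*}
\int g'\tau\,dr=4\int\Big(g'|\partial_ru|^2-\frac{g''}r|u|^2\Big)dx\geq4\int_{r\leq R}|\partial_ru|^2dx,\\
\int g''n'\,dr\geq-\frac{CN}{R^2},\qquad\int|\nabla v|^2\leq\int_{r\leq R}|\nabla u|^2+\frac{CN}{R^2}.
\end{gather*}
The kernel of $I_g$ is non-negative, and it equals $|x-y|^{-1}$ when $|x|,|y|\leq R$. Therefore
$$I_g\geq\iint\frac{|v(x)|^2|v(y)|^2}{|x-y|}\,dx\,dy,\qquad\int\frac g{r^2}\,n\,dr\leq\int\frac{|v|^2}{|x|}+\frac{2N}R.$$
With these estimates, \eqref{eq:vir} yields
$$\frac d{dt}\int g\iota\,dr\geq2\int|\nabla v|^2+2\cE_1(v)-\frac{CN}R\geq2\int_{r\leq R/2}|\nabla u|^2-2e_c-\frac{CN}R.$$
The quantity $\int g\iota\,dr$ is bounded in time. We average over $[0,T]$, and let first $T\to\infty$ and then $R\to\infty$. This proves the inequality in \eqref{eq:kin}. In particular, $\int|\nabla v|^2\leq e_c$ for every $v\in\ccA_1$.

Let $u_c\in\ccA_1$ be the minimizer, and write its three energy terms as $\cE_1(u_c)=K-A+D$. Minimality under multiplication by constants gives $K-A+2D=0$. Minimality under mass-preserving dilations gives $2K-A+D=0$. Hence $D=K$, $A=3K$ and $K=e_c$, which is the equality in \eqref{eq:kin}. Finally, the Coulomb uncertainty principle $A\leq\sqrt{t_cK}$ gives $e_c\leq t_c/9$. Since $u_c$ is radial, \eqref{eq:mass-rad} shows that $e_c<1.356/9<0.151$. The proof of Theorem~\ref{thm:main} is complete.\qed

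\section{Extension: Many-Body Schr\"odinger Theory}\label{sec:many}

We now consider the operator
$$H(N,Z)=\sum_{j=1}^N\Big(-\Delta_{x_j}-\frac Z{|x_j|}\Big)+\sum_{j<k}\frac1{|x_j-x_k|}$$
on $L^2(\R^{3N})$, with no symmetry imposed. Lieb \cite{Lieb-84} proved that it has no ground state for $N\geq2Z+1$. Stronger bounds are known for fermions \cite{Nam-12,HPS}, and the bound $Z+C$ under strict binding is announced in \cite{OAI}. These results do not cover eigenvalues embedded in the continuous spectrum. For those, the known condition is $N\geq4Z+1$ \cite{LL}; see also \cite{Nam-22}. The following condition is better for every $Z>1$.

\begin{theorem}[Absence of eigenvalues]\label{thm:many}
If $N\geq2Z+2\sqrt Z+1$, then $H(N,Z)$ has no eigenvalue.
\end{theorem}

\begin{proof}
Let $\Psi$ be a normalized eigenfunction. Following the proof of \cite[Theorem~3]{LL}, we use the virial identity in each variable, here with $g=R^2b_0(r/R)$. The kinetic terms are at least $-CN/R$, the nuclear terms are at least $-2ZN$, and the pair kernels are non-negative. As $R\to\infty$, Fatou's lemma gives
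\begin{equation}\label{eq:mb}
\Big\langle\Psi,\sum_{j\neq k}F(x_j,x_k)\Psi\Big\rangle\leq2ZN,\qquad F(x,y)=\frac{(|x|x-|y|y)\cdot(x-y)}{|x-y|^3}.
\end{equation}

We bound $F$ from below by a bounded kernel of positive type. Let $z=\min(|x|,|y|)/\max(|x|,|y|)$ and $\theta=\omega_x\cdot\omega_y$. For $0<\lambda\leq1$, put $w=\lambda z$, $d=(1+w^2-2w\theta)^{1/2}$ and
$$F_\lambda=\big(1+(1-z)w\partial_w\big)\frac1d=\frac{1+z}{2d}+\frac{(1-z)(1-w^2)}{2d^3}.$$
Then $F_1=F$. Differentiating, and using $d\leq1+w$, we find
\begin{align*}
2d^3\Big(\lambda\partial_\lambda+\frac12\Big)F_\lambda&=\frac{(1+z)(1-w^2)}2+(1-z)\Big(\frac{3(1-w^2)^2}{2d^2}-1-w^2\Big)\\
&\geq\frac{(1+z)(1-w^2)}2+(1-z)\Big(\frac32(1-w)^2-1-w^2\Big).
\end{align*}
For fixed $w$, the last expression is affine in $z\in[w,1]$. It equals $(1-w)^3$ at $z=w$ and $1-w^2$ at $z=1$, so it is non-negative. Thus $\sqrt\lambda F_\lambda$ is non-decreasing in $\lambda$, and $F\geq\sqrt\lambda F_\lambda$.

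For $\lambda<1$, the generating function of the Legendre polynomials $\mathsf P_\ell$ gives
$$F_\lambda(x,y)=\sum_{\ell\geq0}\lambda^\ell\,k_\ell\Big(\log\frac{|x|}{|y|}\Big)\mathsf P_\ell(\theta),\qquad k_\ell(s)=(\ell+1)e^{-\ell|s|}-\ell e^{-(\ell+1)|s|}.$$
We have $k_0\equiv1$. For $\ell\geq1$, the Fourier transform of $k_\ell$ is
$$2\ell(\ell+1)\Big(\frac1{\ell^2+\xi^2}-\frac1{(\ell+1)^2+\xi^2}\Big)\geq0.$$
By the addition theorem for spherical harmonics, each term of the series is therefore a kernel of positive type. Keeping only $\ell=0$, we get $\sum_{j,k}F_\lambda(x_j,x_k)\geq N^2$. Since $F_\lambda(x,x)=(1-\lambda)^{-1}$, it follows that
$$\sum_{j\neq k}F(x_j,x_k)\geq\sqrt\lambda\Big(N^2-\frac N{1-\lambda}\Big).$$
We insert this in \eqref{eq:mb} and choose $\lambda=\sqrt Z/(1+\sqrt Z)$. The result is
$$N\leq2Z\sqrt{1+Z^{-1/2}}+\sqrt Z+1<2Z+2\sqrt Z+1.\qedhere$$
\end{proof}

\end{document}
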